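\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\defproblem}[3]{\medskip\noindent\fbox{\begin{minipage}{0.96\columnwidth}#1\\ \textbf{Input:} #2\\ \textbf{Question:} #3\end{minipage}}\medskip}

\title{Set Cover and Multilinear Monomial Detection Reduce to Clique via Sparse Representative Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a sparsification lemma for representative sets. If a solution of size $k$ is assembled from $m$ equal pieces, the classical bound leaves $\binom{k}{k/m}$ candidates for each piece. We show that after branching in $2^{\eps k}$ ways only $2^{O(k/m)}$ candidates per piece are needed, with a hidden constant that does not depend on $m$.

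This gives a deterministic reduction from weighted multilinear monomial detection to \textsc{Clique} that loses only a constant factor in the exponent. If $t$-\textsc{Clique} can be solved in $O(N^{t/8})$ time for a single $t$, then multilinear monomial detection, \textsc{Steiner Tree}, and \textsc{Set Cover} with sets of unbounded size can be solved with base $1.9994$ instead of $2$. If \textsc{Clique} can be solved in $f(t)N^{o(t)}$ time, then these problems and \textsc{Chromatic Number} can be solved with base $1+\eps$ for every $\eps>0$. Hence the exponential hardness of any one of them implies the $N^{\Omega(t)}$ lower bound for \textsc{Clique}, which used to rest on the recently refuted Exponential Time Hypothesis.

We do not break the $2^k$ barrier unconditionally. Without any assumption, we obtain a deterministic $5.03^k$ time algorithm for weighted monomial detection over linear matroids.
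\end{abstract}

\section{Introduction}

Many algorithms for NP-hard problems take $2^k$ time because they maintain a table that records which elements a partial solution has used. Algebraic sieves~\cite{KW} and representative sets~\cite{Monien,Marx,BCKN,FLPS} are two general ways to keep this table small. Nederlof~\cite{Ned} showed that representative sets can match the sieves up to lower order terms, while being deterministic and handling weights. After his work, the remaining bottleneck is the size of the table itself.

The refutation of the Exponential Time Hypothesis (ETH)~\cite{Ant,OAI} has removed this bottleneck for problems that can be rewritten as \emph{sparse} constraint satisfaction problems. These include \textsc{Hamiltonicity}, \textsc{Set Cover} with small sets~\cite{KKN,CMZ}, and undirected $k$-\textsc{Path}~\cite{ELSX}. For general \textsc{Set Cover}, \textsc{Steiner Tree} and multilinear monomial detection the base is still $2$; see~\cite{KK}. The refutation also removed the usual justification~\cite{CHKX} for the claim that finding a clique on $t$ vertices takes $N^{\Omega(t)}$ time. That claim is the starting point of many tight lower bounds in parameterized complexity~\cite[Chapter 14]{Book}.

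In this paper we connect the two questions. We show that the $2^k$ table can be replaced by instances of $t$-\textsc{Clique} that have only $2^{O(k)}$ candidate solutions, however large the constant $t$ is.

\subsection{Multilinear Monomial Detection and \textsc{Clique}.}

We study the following problem (see Section~\ref{sec:prel} for definitions). It is the monomial summation problem of~\cite{Ned} over the min-sum semiring, without the requirement that the circuit be skewed.

\defproblem{\textsc{Weighted Multilinear Monomial Detection}}{A weighted monotone circuit $C$, an integer $k$, and a budget $W\ge 2$.}{The minimum weight of a multilinear monomial of degree $k$ of $C$, if this weight is at most $W$.}

Let $H$ denote the binary entropy function. In $t$-\textsc{Clique} we must decide whether an $N$-vertex graph has a clique on $t$ vertices.

\begin{theorem}\label{thm:main}
Suppose that $t$-\textsc{Clique} can be solved in $O(N^{\alpha t})$ time, for some constants $t$ and $\alpha\ge 2/t$. Let $0<\delta<1/2$ and $\eps>0$, and put
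\[
\gamma:=H(\delta)\cdot\max\{3,\;1+\alpha/\delta\}.
\]
Then \textsc{Weighted Multilinear Monomial Detection} can be solved in $2^{(\gamma+\eps)k}(|C|\cdot W)^{O(1)}$ time. If $t$-cliques can be counted in $O(N^{\alpha t})$ time, then $W$ can be replaced by $\log W$. The reduction is deterministic.
\end{theorem}

The point is that $\gamma$ does not depend on $t$; only the degree of the polynomial does. For $\alpha=1/8$ and $\delta=1/25$ we get $\gamma<0.9995$. For $\delta=\alpha/2$ we get $\gamma=3H(\alpha/2)$, which tends to $0$ with $\alpha$. Table~\ref{tab} compares this with earlier work. Read as a hardness result, the theorem has the following consequences.

\begin{corollary}\label{cor:lb}
\begin{enumerate}
\item[(a)] Suppose that \textsc{Set Cover} on $n$ elements cannot be solved in $1.9994^n$ time, up to factors polynomial in the input size. Then for every $t\ge16$, neither $t$-\textsc{Clique} nor $t$-\textsc{Sum} can be solved in $O(N^{t/8})$ time. Moreover, for every $\sigma<1/8$, \textsc{CNF-Sat} with $n$ variables and $m$ clauses cannot be solved in $2^{\sigma n}m^{O(1)}$ time.
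\item[(b)] Suppose that \textsc{Clique} can be solved in $f(t)N^{o(t)}$ time. Then for every $\eps>0$, \textsc{Set Cover} on $p$ elements and unweighted \textsc{Steiner Tree} with $p$ terminals can be solved in $(1+\eps)^p$ time, up to polynomial factors.
\end{enumerate}
\end{corollary}

Here $t$-\textsc{Sum} asks, given $t$ lists of at most $N$ integers from $\{0,\dots,N^t\}$ and a target, whether one can pick one integer from each list so that they sum to the target. For even $t$, the bound in (a) is within a factor $4$ of the exponent of meet-in-the-middle.

Theorem~\ref{thm:main} does not give an unconditional algorithm faster than $2^k$. The classical algorithm for \textsc{Clique}~\cite{NP} has $\alpha=\omega/3$, and we know of no algorithm with $\alpha$ near $1/8$.

\begin{table}[t]
\centering\small
\begin{tabular}{|l|l|c|c|l|}
\hline
Assumption & Run time & Determ. & Weights & Reference\\
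\hline\hline
none & $2^k$ & $\times$ & $\times$ & \cite{KW}\\
none (skewed circuits) & $2^{k+o(k)}$ & \checkmark & \checkmark & \cite{Ned}\\
$\mathsf{FPT}=\mathsf{W}[1]$ & $2^{o(k)}$ & \checkmark & $\times$ & \cite{KK}\\
\hline\hline
$t$-\textsc{Clique} in $O(N^{t/8})$ for one $t$ & $1.9994^k$ & \checkmark & \checkmark & \textbf{this work}\\
\textsc{Clique} in $f(t)N^{o(t)}$ & $(1+\eps)^k$ & \checkmark & \checkmark & \textbf{this work}\\
\hline
\end{tabular}
\caption{Algorithms for multilinear monomial detection, omitting polynomial factors. In the last two rows, weights written in binary require the clique algorithm to count. In the last row the degree of the polynomial depends on $\eps$. A run time of $2^{o(k)}$ times a fixed polynomial would imply $\mathsf{FPT}=\mathsf{W}[1]$~\cite{KK}.}
\label{tab}
\end{table}

\subsection{Representative sets for many pieces.}

There is a natural way to reduce to \textsc{Clique}, used in~\cite{KK}. Cut the solution into $t$ pieces of size $k/t$, list the candidates for each piece, and join two candidates if they are disjoint. Representative sets bring each list down to $N=\binom{k}{k/t}\approx(et)^{k/t}$ candidates, and for a single list this is optimal~\cite{Bol}. The resulting run time is about $2^{\alpha k\log(et)}$.

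Because of the factor $\log(et)$, this reduction gives nothing unless $\alpha=O(1/\log t)$. The factor matters, since the algorithms that refute ETH save only the square root of a logarithm in the exponent. Our main tool, Theorem~\ref{thm:sparse}, removes it. It replaces the lists by about $2^{H(\delta)k}$ \emph{boxes}, each consisting of one sublist per piece. In every box a piece of size $s$ has about $2^{sH(\delta)/\delta}$ candidates, and some box contains an optimal solution.

\subsection{Intuition behind our proof for Theorem~\ref{thm:main}.}

Consider any group of pieces of total size $\delta k$. If we treat the group as one piece, it has a representative set of size $\binom{k}{\delta k}$. That is $H(\delta)/\delta$ bits per element, no matter how many pieces the group has, whereas a single piece may need $\log t$ bits per element. So the pieces of a solution that is canonical on every such group must be strongly correlated.

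We use this correlation as follows. Reveal pieces of the solution one at a time, choosing each time a piece that is very unlikely given the pieces revealed so far. Each revelation cuts down the number of consistent canonical groups by a large factor. Hence the process stops before $\delta k$ elements have been revealed. At that point every remaining piece is likely, so it lies in a short list. The revealed pieces determine the box.

For this to work, the representative sets of different groups must be compatible: a part of a canonical group must again be canonical. We get this by taking greedy bases in the exterior algebra with respect to one fixed order.

\subsection{Applications beyond Theorem~\ref{thm:main}.}

\textsc{Chromatic Number} is not covered by Theorem~\ref{thm:main}, since a graph can have exponentially many independent sets. Our tool still applies.

\begin{theorem}\label{thm:chrom}
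If \textsc{Clique} can be solved in $f(t)N^{o(t)}$ time, then for every $\eps>0$ the chromatic number of an $n$-vertex graph can be computed in $O((1+\eps)^n)$ time.
\end{theorem}

Nederlof~\cite[Question 1]{Ned} asks whether the Gaussian elimination in representative set algorithms can be avoided for compatibility matrices other than disjointness, in particular for matroids. For linear matroids of rank $k$, one elimination on the full table costs about $2^{\omega k}$. We do not reach $2^k$, but we show that $2^{\omega k}$ can be beaten. In \textsc{Weighted Independent Monomial Detection}, every variable comes with a vector in $\F^k$, and the vectors of the monomial must form a basis.

\begin{theorem}\label{thm:matroid}
Let $\omega>2$ be such that $D\times D$ matrices over $\F$ can be multiplied with $O(D^\omega)$ operations. For every $\eps>0$, \textsc{Weighted Independent Monomial Detection} can be solved deterministically in $2^{(\omega H(1/\omega)+\eps)k}(|C|\log W)^{O(1)}$ time and field operations.
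\end{theorem}

With $\omega=2.372$~\cite{ADVXXZ} the base is below $5.03$, while $2^\omega>5.17$. The best earlier deterministic base we know for weighted general circuits is $7.7703$~\cite{FLPSprod}.

\subsection{Related work and comparison with our approach.}

The closest works are~\cite{KKN} and~\cite{KK}. Koana, Kumabe and Nederlof~\cite{KKN} apply the container method to a downward-closed family of canonical partial solutions. They use it to sparsify \textsc{Hamiltonicity} and \textsc{Set Cover} with sets of size $o(\sqrt{\log n})$. Chen, Mao and Zhang~\cite{CMZ} also sparsify \textsc{Set Cover} with small sets. Our revealing process is a size-weighted variant of the container lemma in~\cite[Lemma 3.1]{KKN}, which goes back to~\cite{KWi}. We apply it to a constant number of pieces of \emph{linear} size, over an unbounded universe, and in any linear matroid.

Koana and Kumabe~\cite{KK} cut parse trees into pieces and assemble the pieces with a clique algorithm, assuming $\mathsf{FPT}=\mathsf{W}[1]$. Our Lemma~\ref{lem:split} follows their cutting step. Representative sets via exterior algebra are due to Lov\'asz~\cite{Lov}; see also~\cite{Marx,FLPS}. That greedy bases are closed under restriction is the usual property of standard monomials. Our treatment of large weights combines known tricks from~\cite{ALW,CH,NLZ}.

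The $N^{\Omega(t)}$ bound for \textsc{Clique} also follows, by a direct encoding, from the exponential hardness of dense problems with $n$ Boolean variables such as \textsc{Max-Cut}. The direct encoding of \textsc{Set Cover} has a superlinear number of bits. Cygan et al.~\cite{Cygan} asked how \textsc{Set Cover} relates to \textsc{CNF-Sat}. Corollary~\ref{cor:lb}(a) gives one direction, up to a constant factor in the exponent.

\subsection*{Organization.}
Section~\ref{sec:prel} fixes notation. Section~\ref{sec:apps} states our tool and derives Theorem~\ref{thm:main}, Corollary~\ref{cor:lb} and Theorem~\ref{thm:chrom} from it. Section~\ref{sec:constr} constructs the tool and proves Theorem~\ref{thm:matroid}.

\section{Preliminaries and notation}\label{sec:prel}

We write $[n]=\{1,\dots,n\}$, and logarithms are binary. We use that $\sum_{j\le\beta k}\binom kj\le2^{H(\beta)k}$ for $\beta\le1/2$. Hidden constants may depend on the fixed parameters $t,\alpha,\delta,\eta,\eps$.

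\paragraph{Circuits.}
A \emph{weighted monotone circuit} $C$ has $|C|$ gates, one of which is the output. An input gate is labeled by a variable $x_e$ with $e\in[n]$, or by a weight in $\{0,\dots,W\}$. Every other gate is a sum or a product of two earlier gates. We assume $k\le n\le|C|$.

A \emph{parse tree} for a gate $g$ has a root labeled $g$. If $g$ is an input gate, the root is a leaf. If $g$ is a sum, the root has one subtree, which is a parse tree for one of the two inputs. If $g$ is a product, it has one such subtree for each input. The weight of a parse tree is the sum of the weights at its leaves. A \emph{multilinear monomial of degree $k$} of $C$ is given by a parse tree for the output with exactly $k$ variable leaves, carrying distinct variables.

\paragraph{Exterior algebra.}
Fix vectors $\vv_1,\dots,\vv_n\in\F^k$. For $A=\{e_1<\dots<e_j\}\subseteq[n]$ put $\vv_A:=\vv_{e_1}\wedge\dots\wedge\vv_{e_j}$, with $\vv_\emptyset=1$. This vector lies in a space of dimension $\binom kj$, and its coordinates are $j\times j$ minors. We have $\vv_A\wedge\vv_B=0$ if $A$ and $B$ intersect, and $\vv_A\wedge\vv_B=\pm\vv_{A\cup B}$ otherwise. Also, $\vv_A\ne0$ if and only if the vectors indexed by $A$ are linearly independent.

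A \emph{solution} is a multilinear monomial of degree $k$ whose variable set $A$ has $\vv_A\neq0$. For \textsc{Weighted Multilinear Monomial Detection} we take the \emph{Vandermonde vectors} $\vv_e=(1,e,\dots,e^{k-1})$ over $\F_p$, for a prime $n<p\le2n$. Any $k$ of them are independent, so every multilinear monomial of degree $k$ is a solution.

\paragraph{Greedy bases.}
The \emph{greedy basis} of a sequence of $q$ vectors in $\F^D$ consists of the vectors that are not in the span of their predecessors. Every vector of the sequence is in the span of the basis vectors that do not come after it. The greedy basis can be computed with $O((q+D)D^{\omega-1})$ field operations~\cite{BCKN,FLPS}. Except in Theorem~\ref{thm:matroid}, we only use this with $\omega=3$.

\paragraph{List systems.}
A \emph{list system} consists of families $\cF_1,\dots,\cF_m$. Each member of $\cF_i$ is a subset of $[n]$ of size $s_i$ and has a weight in $\{0,\dots,W\}$. For $I\subseteq[m]$ let $s(I):=\sum_{i\in I}s_i$. We require $s([m])\le k$.

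An \emph{$I$-selection} is a tuple $a=(A_i)_{i\in I}$ with $A_i\in\cF_i$. Its size is $s(I)$ and its weight is the sum of the weights of its members. Its vector is $\vv(a):=\bigwedge_{i\in I}\vv_{A_i}$, with the factors in increasing order of $i$. We write $a_J$ for the restriction of $a$ to $J\subseteq I$. A selection is \emph{full} if $I=[m]$. It \emph{fits} a set $B\subseteq[n]$ if $\vv(a)\wedge\vv_B\ne0$.

\section{Sparse Representative Sets: Statement and Applications}\label{sec:apps}

\begin{definition}
A \emph{box} is a tuple $(\cF'_1,\dots,\cF'_m)$ with $\cF'_i\subseteq\cF_i$. A collection of boxes \emph{represents} the list system if the following holds for every $B\subseteq[n]$. If some full selection fits $B$, then a minimum weight full selection that fits $B$ lies in $\cF'_1\times\dots\times\cF'_m$ for one of the boxes.
\end{definition}

The following theorem is our main tool. It is proved in Section~\ref{sec:constr}.

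\begin{theorem}[Sparse Representative Sets]\label{thm:sparse}
Consider a list system with $s_i\le s$ and $|\cF_i|\le L$ for all $i$. Let $d\ge1$ be an integer with $d+s\le k/2$, and put $Z:=2^m\binom{k}{d+s}$. In $Z^3L\,(nm\log W)^{O(1)}$ time and field operations, one can deterministically compute at most $Z$ boxes that represent the system, such that every box satisfies
\[
|\cF'_i|\le Z^{s_i/d}\qquad\text{for all }i\in[m].
\]
\end{theorem}

To apply it to circuits, we first turn a circuit into list systems.

\begin{lemma}\label{lem:split}
Let $2\le s\le k/2$ and $m_0:=\lfloor2k/s\rfloor+1$. In $\binom ks^4|C|^{O(m_0)}(\log W)^{O(1)}$ time and field operations, one can compute $|C|^{O(m_0)}$ list systems with the following properties.
\begin{enumerate}
\item Each system has $m\le m_0$ lists, with $s_i\le s$, $s([m])=k$ and $|\cF_i|\le\binom ks$.
\item For every $w\le W$, the circuit has a solution of weight at most $w$ if and only if some system has a full selection $a$ of weight at most $w$ with $\vv(a)\ne0$.
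\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{shape} consists of a tree on $[m]$ rooted at $1$, where $m\le m_0$, gates $g_1,\dots,g_m$ with $g_1$ the output, and integers $0\le s_i\le s$ that sum to $k$. There are $|C|^{O(m_0)}$ shapes, and we build one system for each. Let $\mathrm{ch}(i)$ be the set of children of $i$.

For $J\subseteq[m]$, a \emph{$(g,J)$-fragment} is defined like a parse tree for $g$, except that it has one \emph{hole} for each $j\in J$. This hole is a leaf labeled $g_j$ that carries neither a variable nor a weight. Given a $(g_i,\mathrm{ch}(i))$-fragment for every $i$, we can substitute the fragments into the holes and obtain a parse tree for the output.

Conversely, every solution arises in this way from some shape, with $s_i$ variable leaves in the $i$-th fragment. To see this, visit the non-root nodes of its parse tree bottom-up. Whenever the remaining subtree of a node has more than $s/2$ variable leaves, cut it off and leave a hole in its place. We make fewer than $2k/s$ cuts. Since a node has at most two children, every fragment has at most $s$ variable leaves.

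Fix a shape. For all $g$, $J$ and $r\le s$ we compute a family $\cR(g,J,r)$ of at most $\binom kr$ weighted $r$-sets such that:
\begin{enumerate}
\item[(i)] every member $(A,w)$ is the variable set and weight of a $(g,J)$-fragment with distinct variables;
\item[(ii)] if a $(g,J)$-fragment has distinct variables, variable set $A$ of size $r$, and weight $w\le W$, then $\vv_A$ is in the span of the vectors $\vv_{A'}$ with $(A',w')\in\cR(g,J,r)$ and $w'\le w$.
\end{enumerate}
We process the gates in topological order. The candidates for $\cR(g,J,r)$ are:
\begin{itemize}
\item $(\emptyset,0)$, if $J=\{j\}$, $g=g_j$ and $r=0$;
\item the one-node parse tree, if $g$ is an input gate with $r$ variables and $J=\emptyset$;
\item the members of $\cR(g',J,r)$ and $\cR(g'',J,r)$, if $g$ is the sum of $g'$ and $g''$;
\item if $g$ is the product of $g'$ and $g''$, all pairs $(A'\cup A'',w'+w'')$ with $A'\cap A''=\emptyset$, where $(A',w')\in\cR(g',J',r')$ and $(A'',w'')\in\cR(g'',J\setminus J',r-r')$ for some $J'\subseteq J$ and $r'\le r$.
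\end{itemize}
By induction the candidates satisfy (i) and (ii). For products this uses that $\wedge$ is bilinear and vanishes on intersecting sets. We discard the candidates of weight above $W$, sort the others by weight, and keep the greedy basis. This preserves (i) and (ii). There are at most $\binom ks^2|C|^{O(m_0)}$ candidates, in dimension at most $\binom ks$, which gives the run time.

Let $\cF_i:=\cR(g_i,\mathrm{ch}(i),s_i)$. By (i), a full selection with a nonzero vector yields a solution of the same weight. Conversely, let a solution of weight at most $W$ have fragments with variable sets $A_1,\dots,A_m$. Then $\vv_{A_1}\wedge\dots\wedge\vv_{A_m}\ne0$. Expand every factor using (ii). Some term of the expansion is nonzero, and it belongs to a full selection of no larger weight.
\end{proof}

\subsection{Application to \textsc{Weighted Multilinear Monomial Detection}.}\label{sec:mmd}

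We prove Theorem~\ref{thm:main}. Fix a small constant $\eta>0$ with $\delta+2\eta\le1/2$. If $k<2/\eta$, we try all $k$-sets of variables and run a dynamic program over their subsets, which takes polynomial time. Otherwise put
\[
s:=\lfloor\eta k\rfloor,\qquad d:=\lceil\delta k\rceil,\qquad h:=H(\delta+2\eta).
\]
Then $s\ge2$, $d+s\le(\delta+2\eta)k$, and $m_0\le4/\eta+1$ is a constant.

Apply Lemma~\ref{lem:split} with the Vandermonde vectors, and apply Theorem~\ref{thm:sparse} to each resulting system. Here $L\le2^{H(\eta)k}$ and $Z=O(2^{hk})$. A full selection fits $B=\emptyset$ if and only if its sets are pairwise disjoint. So it remains to find, in each box, the minimum weight of a full selection of pairwise disjoint sets.

Partition $[m]$ into groups $I_1,\dots,I_t$ by repeatedly adding an index to a group of currently smallest size. Then $s(I_g)\le k/t+s$ for all $g$. Build a $t$-partite graph as follows. Part $g$ has one vertex for every $I_g$-selection from the box whose sets are pairwise disjoint, and the vertex gets the weight of the selection. Two vertices in different parts are adjacent if their sets are disjoint from each other. The $t$-cliques are exactly the full selections of pairwise disjoint sets in the box. Every part has at most $N$ vertices, where
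\begin{equation}\label{eq:N}
N:=\big\lceil Z^{(k/t+s)/d}\big\rceil=O\big(2^{h(1+t\eta)k/(\delta t)}\big).
\end{equation}

To handle the weights, enumerate all $(\theta_1,\dots,\theta_t)\in\{0,\dots,W\}^t$. Keep in part $g$ only the vertices of weight $\theta_g$, and run the $t$-\textsc{Clique} algorithm. Since $\alpha t\ge2$, building the graphs costs at most a polynomial factor more than running this algorithm. The total time is
\[
\big(L_0^4+Z^3L_0+Z\cdot N^{\alpha t}\big)(|C|\cdot W)^{O(1)},\qquad\text{where }L_0:=2^{H(\eta)k}.
\]
As $\eta\to0$, the exponents of the three terms, divided by $k$, tend to $0$, $3H(\delta)$ and $H(\delta)(1+\alpha/\delta)$. Choosing $\eta$ small enough proves the first claim.

For the second claim, we replace the enumeration of the $\theta_g$ by the next lemma, with a sufficiently small $\eps$.

\begin{lemma}\label{lem:weights}
Suppose that $t$-cliques can be counted in $O(N^\beta)$ time, where $\beta\ge2$, and let $\eps>0$. Then the minimum weight of a $t$-clique in a $t$-partite graph with $\ell$-bit vertex weights can be computed deterministically in $N^{\beta+\eps}\ell^{O(1)}$ time.
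\end{lemma}

\begin{proof}
\emph{Step 1: small numbers (following~\cite{ALW}).} Suppose that all weights and a target $\theta$ are below $2^{b^2}$. Write them with $b$ digits in base $2^b$, and let $\dd(u)\in\mathbb Z^b$ be the digit vector of the weight of $u$. If a clique $u_1,\dots,u_t$ has weight $\theta$, then $\sum_g\dd(u_g)$ is determined by $\theta$ and the carries of the addition. Each carry is below $t$. So we can list at most $t^b$ distinct vectors $\mathbf y$ such that a clique has weight $\theta$ if and only if $\sum_g\dd(u_g)$ is one of them.

Fix $\mathbf y$. The equation $\|\sum_g\dd(u_g)-\mathbf y\|^2=0$ is a condition on the inner products $\langle\dd(u_g),\dd(u_{g'})\rangle$ and $\langle\dd(u_g),\mathbf y\rangle$. These are $O(t^2)$ integers of $O(b)$ bits, and each depends on one vertex or one edge. Enumerate all values for them that satisfy the equation. For each choice, delete the vertices and edges that disagree with it, and count the remaining cliques. This counts every clique of weight $\theta$ exactly once, using $2^{O(b)}$ calls.

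Hence, for any modulus $M$, we can count the cliques of weight congruent to $\theta$ modulo $M$ with $2^{O(\sqrt{\log M})}$ calls. We reduce the weights modulo $M$ and try the $t$ targets $(\theta\bmod M)+jM$ for $0\le j<t$.

\emph{Step 2: choosing a modulus (as in~\cite{CH}).} Let $\theta$ have $\ell+O(1)$ bits. Call a clique \emph{false} for $M$ if its weight is congruent to $\theta$ modulo $M$ but differs from $\theta$. The difference has at most $\lambda=\ell+O(1)$ prime divisors. So for a random $p$ among the first $2\lambda$ primes, a clique that is false for $M$ remains false for $Mp$ with probability at most $1/2$.

Start with $M=1$. Repeatedly replace $M$ by $Mp$, for the prime $p$ that minimizes the count of Step 1. Cliques of weight $\theta$ are counted for every modulus, so each round at least halves the number of false cliques. After $\lceil t\log N\rceil+1$ rounds none is left, and we know the number of cliques of weight exactly $\theta$. Throughout, $\log M=O(\log N\log\lambda)$. By the AM-GM inequality, $2^{O(\sqrt{\log M})}\le N^{\eps/2}\lambda^{O(1)}$.

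\emph{Step 3: scaling (as in~\cite{NLZ}).} First check that a clique exists. Let $\mathrm{opt}_j$ be the minimum clique weight when every weight $w$ is replaced by $\lfloor w/2^j\rfloor$. Then $\mathrm{opt}_\ell=0$ and $2\,\mathrm{opt}_{j+1}\le\mathrm{opt}_j\le2\,\mathrm{opt}_{j+1}+t$. So $(t+1)\ell$ applications of Step 2 determine $\mathrm{opt}_0$.
\end{proof}

\subsection{Application to lower bounds.}

We prove Corollary~\ref{cor:lb}. Sets $S_1,S_2,\ldots\subseteq[n]$ contain a cover with at most $b\le n$ sets if and only if
\[
\Big(1+\sum_i\prod_{e\in S_i}(1+x_e)\Big)^b
\]
has a multilinear monomial of degree $k=n$. Unweighted \textsc{Steiner Tree} with $k$ terminals also reduces to detecting a multilinear monomial of degree $k$ in a monotone circuit of polynomial size~\cite[Proposition 2.6]{KK}. In both cases we read the constant $1$ as the weight $0$.

An $f(t)N^{o(t)}$ time algorithm provides, for every $\alpha>0$, a constant $t\ge2/\alpha$ for which $t$-\textsc{Clique} is solvable in $O(N^{\alpha t})$ time. Theorem~\ref{thm:main} with $\delta=\alpha/2$ then gives (b).

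For (a), take $\alpha=1/8$ and $\delta=1/25$. Since $H(1/25)<0.2423$, we have $\gamma<0.2423\cdot4.125<0.9995$, and $2^{0.9995}<1.9994$. This proves the claim for $t$-\textsc{Clique}.

For $t$-\textsc{Sum}, follow Section~\ref{sec:mmd} on the \textsc{Set Cover} circuit. Map each vertex of the $t$-partite graph to $\sum_e2^{e-1}$, where $e$ ranges over the elements of its sets. One vertex from each part contributes $n$ powers of two in total. These sum to $2^n-1$ if and only if they are distinct, because a sum of $n$ powers of two with a repetition has fewer than $n$ ones in binary. The numbers are in the allowed range, since $N^t\ge\binom kd^{k/d}\ge(k/d)^k\ge2^n$. The run time calculation is unchanged.

Finally, $t$-\textsc{Clique} is expressed by a CNF formula with $t\lceil\log N\rceil$ variables and $O(N^2)$ clauses, each of which forbids one pair of vertex names in one pair of positions. A $2^{\sigma n}m^{O(1)}$ time algorithm thus solves $t$-\textsc{Clique} in $O(N^{\sigma t+c})$ time, for a constant $c$ independent of $t$. If $\sigma<1/8$, this is $O(N^{t/8})$ for large $t$. \qed

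\subsection{Application to \textsc{Chromatic Number}.}

We prove Theorem~\ref{thm:chrom}. Small color classes are handled by Theorem~\ref{thm:sparse}, and the few large classes are encoded directly. We first find a gap between the two scales.

Fix $0<\delta\le1/8$, and let $h:=H(2\delta)$ and $R:=\lceil1/\delta\rceil$. Put $\eta_0:=\delta/4$. Given $\eta_j$, choose $t_j$ and $\alpha_j\ge2/t_j$ such that $t_j$-\textsc{Clique} is solvable in $O(N^{\alpha_jt_j})$ time and
\begin{equation}\label{eq:alpha}
\alpha_j\big(2h/\delta+\log(1/\eta_j+1)\big)\le h.
\end{equation}
Then put $\eta_{j+1}:=\min\{\eta_j/2,\,1/(2t_j)\}$. We may assume that $n$ is large.

Consider an optimal coloring of $G=(V,E)$. For some $0\le j<R$, the classes with size in $(\eta_{j+1}n,\eta_jn]$ cover a set $Y$ of at most $\delta n$ vertices. There are $q\le1/\eta_j$ larger classes; let $B$ be their union. Merge the smaller classes greedily into $m\le1/\eta_{j+1}+1$ bundles of size at most $s:=\lfloor2\eta_{j+1}n\rfloor$. Say bundle $i$ has $s_i$ vertices and consists of $c_i$ classes.

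We enumerate $j$, $Y$, $q$, $m$ and all $s_i$ and $c_i$. There are $2^{hn}n^{O(1)}$ choices. For each choice we compute $\chi(G[Y])$, and the families $\cF_i$ of all $c_i$-colorable $s_i$-subsets of $V\setminus Y$. The standard dynamic program, which takes $3^r$ time on $r$ vertices up to polynomial factors, does this in $2^{2hn}n^{O(1)}$ time.

Apply Theorem~\ref{thm:sparse} with $k=n$, the unit vectors of $\F_2^n$, weights zero, and $d:=\lceil\delta n\rceil$. We have $d+s\le2\delta n$, so $Z=O(2^{hn})$ and $L\le2^{hn}$. For the correct choice, the bundles fit $B$. So some box contains pairwise disjoint sets $A_1,\dots,A_m$ that avoid $Y\cup B$. By counting, they cover $V\setminus(Y\cup B)$.

It therefore suffices to decide, for each box, whether it contains a full selection of disjoint sets whose complement in $V\setminus Y$ is $q$-colorable. Every positive answer yields a coloring with $\chi(G[Y])+q+\sum_ic_i$ colors, and we output the least such number.

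Let $t:=t_j$. Form groups $I_1,\dots,I_t$ as in Section~\ref{sec:mmd}. Split $V\setminus Y$ into blocks $V_1,\dots,V_t$ of size at most $\lceil n/t\rceil$. Enumerate nonnegative integers $n_1,\dots,n_t$ that sum to $|V\setminus Y|-s([m])$. A vertex in part $g$ consists of an $I_g$-selection from the box and a proper $q$-coloring of $n_g$ vertices of $V_g$, such that the selected sets and the colored set are pairwise disjoint. Two vertices in different parts are adjacent if all their sets are disjoint from each other and their colorings together are proper. For some choice of the $n_g$ there is a $t$-clique if and only if the desired selection exists.

Since $s\le n/t$, each part has at most $N:=Z^{2/(\delta t)}(q+1)^{\lceil n/t\rceil}$ vertices. By~\eqref{eq:alpha}, $N^{\alpha_jt}=O(2^{hn})$. For each choice of $Y$, the most expensive step is thus the call to Theorem~\ref{thm:sparse}, which takes $2^{4hn}n^{O(1)}$ time. The total time is $2^{5hn}n^{O(1)}$, and $h\to0$ as $\delta\to0$. \qed

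\section{Sparse Representative Sets: Construction}\label{sec:constr}

We now prove Theorem~\ref{thm:sparse}, and then Theorem~\ref{thm:matroid}.

\medskip\noindent\textbf{Standard selections.}
Number the members of each $\cF_i$. For every $I\subseteq[m]$, order the $I$-selections by weight, and break ties lexicographically by these numbers. If two $I$-selections $a,a'$ agree outside $J\subseteq I$, then
\begin{equation}\label{eq:order}
a'<a\quad\text{if and only if}\quad a'_J<a_J.
\end{equation}

\begin{definition}
An $I$-selection $a$ is \emph{standard} if $\vv(a)$ is not in the span of the vectors $\vv(a')$ of the $I$-selections $a'<a$. We let $\cS$ be the set of all standard selections of size at most $d+s$.
\end{definition}

The standard $I$-selections form the greedy basis of all $I$-selections, so there are at most $\binom k{s(I)}$ of them. As $d+s\le k/2$, we get $|\cS|\le Z$. The empty selection is standard.

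\begin{lemma}\label{lem:first}
For every $B\subseteq[n]$, the first full selection that fits $B$, if there is one, is standard.
\end{lemma}
\begin{proof}
Let $a$ be this selection. If $\vv(a)=\sum_{a'<a}c_{a'}\vv(a')$, then $0\ne\vv(a)\wedge\vv_B=\sum_{a'<a}c_{a'}\vv(a')\wedge\vv_B$. So an earlier selection fits $B$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:down}
Every restriction of a standard selection is standard.
\end{lemma}
\begin{proof}
Let $a$ be an $I$-selection and let $J\subseteq I$. There is a sign $\sigma$, depending only on $I$, $J$ and the sizes $s_i$, such that $\vv(a')=\sigma\,\vv(a'_J)\wedge\vv(a'_{I\setminus J})$ for every $I$-selection $a'$. Suppose that $a_J$ is not standard, say $\vv(a_J)=\sum_{b<a_J}c_b\vv(b)$. Let $a^b$ be obtained from $a$ by replacing $a_J$ with $b$. Then $\vv(a)=\sum_bc_b\vv(a^b)$, and $a^b<a$ by~\eqref{eq:order}. So $a$ is not standard.
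\end{proof}

\begin{lemma}\label{lem:compute}
The set $\cS$ can be computed in $Z^\omega L\,(nm\log W)^{O(1)}$ time and field operations.
\end{lemma}
\begin{proof}
Process the nonempty sets $I$ with $s(I)\le d+s$ in order of increasing cardinality. Let $i=\max I$. The \emph{candidates} are the $I$-selections whose restriction to $I\setminus\{i\}$ is standard. By Lemma~\ref{lem:down}, every standard $I$-selection is a candidate.

Sort the candidates and compute their greedy basis. It contains every standard selection. It contains no other candidate, since such a candidate is in the span of earlier standard selections, all of which are candidates. With $D:=\binom k{d+s}$, there are at most $DL$ candidates in dimension at most $D$. There are at most $2^m$ sets $I$, and $2^mD^\omega\le Z^\omega$.
\end{proof}

\noindent\textbf{The boxes.}
For a selection $a$, let $z(a)$ be the number of members of $\cS$ that have $a$ as a restriction. For an $I$-selection $a$, an index $i\notin I$ and $A\in\cF_i$, let $a+_iA$ be the extension of $a$ by $A$ at position $i$.

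We output one box for every $I$-selection $a=(A_i)_{i\in I}$ in $\cS$, namely
\[
\cF^a_i:=\begin{cases}\{A_i\}&\text{if }i\in I,\\[2pt]
\big\{A\in\cF_i:\ z(a+_iA)\ge z(a)\cdot Z^{-s_i/d}\big\}&\text{if }i\notin I.\end{cases}
\]
There are at most $Z$ boxes. For $i\notin I$, a member of $\cS$ extends $a+_iA$ for at most one $A$. Hence $\sum_Az(a+_iA)\le z(a)$. Since $z(a)\ge1$, this gives $|\cF^a_i|\le Z^{s_i/d}$.

To compute the boxes, first compute $\cS$ by Lemma~\ref{lem:compute} with $\omega=3$. Then tabulate the nonzero values of $z$ by going through the at most $2^m$ restrictions of each member of $\cS$. Each box needs at most $mL$ comparisons, which can be made exactly by raising both sides to the power $d$. This is within the claimed run time.

By Lemma~\ref{lem:first}, the next lemma shows that the boxes represent the system. This completes the proof of Theorem~\ref{thm:sparse}.

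\begin{lemma}\label{lem:cover}
Every standard full selection $a=(A_i)_{i\in[m]}$ lies in one of the boxes.
\end{lemma}
\begin{proof}
Choose an inclusion-maximal set $I\subseteq[m]$ such that
\begin{equation}\label{eq:finger}
s(I)\le d\qquad\text{and}\qquad z(a_I)\le Z^{1-s(I)/d}.
\end{equation}
Such a set exists, because $I=\emptyset$ qualifies. By Lemma~\ref{lem:down} we have $a_I\in\cS$. We claim that $a$ lies in the box of $a_I$.

Let $i\notin I$ and $J:=I\cup\{i\}$. Then $s(J)\le d+s$, so $a_J\in\cS$ by Lemma~\ref{lem:down}, and $z(a_J)\ge1$. If $A_i\notin\cF_i^{a_I}$, then
\[
1\le z(a_J)<z(a_I)\cdot Z^{-s_i/d}\le Z^{1-s(J)/d}.
\]
This forces $s(J)<d$. So $J$ satisfies~\eqref{eq:finger}, contradicting the maximality of $I$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:matroid}}

Here we do not form boxes. We enumerate directly the selections that are consistent with $\cS$.

Let $\delta:=1/\omega<1/2$. Choose $\eta$, $s$ and $d$ as in Section~\ref{sec:mmd}, and treat $k<2/\eta$ by brute force as there. Apply Lemma~\ref{lem:split} with the given vectors. For each system, compute $\cS$ by Lemma~\ref{lem:compute}.

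Call a selection \emph{locally standard} if all its restrictions of size at most $d+s$ belong to $\cS$. By Lemmas~\ref{lem:first} and~\ref{lem:down}, the first full selection with a nonzero vector is locally standard, and it has minimum weight among those with a nonzero vector.

We claim that for every $I\subseteq[m]$, the set $X$ of locally standard $I$-selections satisfies $|X|\le Z^{k/d}$. This is clear if $s(I)\le d+s$. Otherwise, split a cycle of $s(I)$ points into consecutive arcs, one of length $s_i$ for each $i\in I$ with $s_i\ge1$. Lists with $s_i=0$ have at most one member and can be ignored.

For a point $x$, let $I_x$ consist of the indices whose arc starts at one of the $d$ points $x,\dots,x+d-1$. Then $s(I_x)\le d+s$, so $X$ has at most $Z$ distinct restrictions to $I_x$. Every index lies in exactly $d$ of the sets $I_x$. Shearer's lemma~\cite{CGFS} states that in this situation $|X|^d$ is at most the product, over all $x$, of the number of distinct restrictions to $I_x$. So $|X|^d\le Z^{s(I)}\le Z^k$, which proves the claim.

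Now compute the locally standard $[j]$-selections for $j=1,\dots,m$. In step $j$, extend each locally standard $[j-1]$-selection by each member of $\cF_j$, and look up the at most $2^m$ restrictions in $\cS$. At the end, evaluate one determinant for every full selection found, and keep the lightest selection whose determinant is nonzero.

Since $k/d\le\omega$, the total cost is $\big(2^{4H(\eta)k}+Z^\omega2^{H(\eta)k}\big)(|C|\log W)^{O(1)}$, where $Z=O(2^{H(1/\omega+2\eta)k})$. Choosing $\eta$ small enough proves the theorem. \qed

\end{document}
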